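\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\swapnumbers
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{propos}[subsection]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\sltwo}{\mathfrak{sl}_2(\R)}
\newcommand{\one}{\mathbf 1}
\newcommand{\Ent}{\mathsf H}
\newcommand{\Ev}{\mathcal E}
\newcommand{\Av}{\mathcal A}
\newcommand{\Cl}{\mathcal C}
\newcommand{\lv}{\mathsf v}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lessapprox}
\newcommand{\ga}{\gtrapprox}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\inj}{inj}

\begin{document}
\title[Sharp polynomial density]{Sharp polynomial density\\ in quotients of $\mathbb H^3$ and $\mathbb H^2\times\mathbb H^2$}
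\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let the upper triangular subgroup of $\SL_2(\R)$ act on an arithmetic quotient of $\SL_2(\C)$ or $\SL_2(\R)\times\SL_2(\R)$. For every initial point and every $T\geq\rho^{-5}$, we determine up to a factor $\rho^{\eps}$ the measure of the $\rho$-neighborhood of the piece of the orbit of norm $T$. The answer is an explicit function of the volumes of the periodic orbits and of their distances from the initial point. This yields sharp exponents in the density theorem of Lindenstrauss and Mohammadi, outside a set of polynomially small measure.

The main tools are restricted projection theorems, the multilinear Kakeya inequality, and the integrality of traces.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Ratner's theorems~\cite{Ra} identify the closure of each orbit of a unipotently generated group in a homogeneous space $G/\Gamma$. They leave open how large a piece of the orbit is needed to fill that closure at a prescribed scale. For semisimple $G$ and general orbits of a non-horospherical group, the first polynomial bounds are due to Lindenstrauss and Mohammadi~\cite{LM}. Their density theorem was strengthened to equidistribution by Lindenstrauss, Mohammadi, and Wang~\cite{LMW}. Other groups are treated in~\cite{Ya,LMWY,LMY}, and random walks by B\'enard and He~\cite{BH}.

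These results are dichotomies: either the orbit is well distributed, or it starts near a periodic orbit of small volume. The exponents are unspecified and depend on the lattice, so the two alternatives match only up to unknown powers. Sharp exponents in related problems have been obtained by spectral methods, notably by Ghosh, Gorodnik, and Nevo~\cite{GGN}; see also Jana and Kamber~\cite{JK}. In the present setting such methods concern almost every initial point.

In this paper we find the exact form of the dichotomy of~\cite{LM}, for every initial point and all large radii.

We use the setting of that paper. Let
\[
G=\SL_2(\C)\quad\text{or}\quad G=\SL_2(\R)\times\SL_2(\R),
\]
and let $H$ be $\SL_2(\R)$, embedded diagonally in the second case. Let $P\subset H$ be the upper triangular subgroup and $B_P(T)=\{p\in P:\|p-\one\|\leq T\}$, where $\one$ is the identity. For a lattice $\Gamma\subset G$, give $X=G/\Gamma$ the metric $d_X$ coming from a right invariant Riemannian metric on $G$. Let $m_X$ be the invariant probability measure, and $X_\eta$ the set of points with injectivity radius at least $\eta$. We study
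\[
M(x,T,\rho)=m_X\bigl\{y\in X: d_X(y,B_P(T).x)\leq\rho\bigr\},
\]
and compare it with
\begin{equation}\label{eq:Theta}
\Theta(x,T,\rho)=\inf_Y\ \vol(Y)\,\rho^2(\rho+\Delta_Y)(1+\Delta_Y),\qquad \Delta_Y=T^2d_X(x,Y).
\end{equation}
Here $Y$ runs over the periodic $H$-orbits, and $\Theta=\infty$ if there are none. The ranges $\Delta_Y\leq\rho$, $\rho\leq\Delta_Y\leq1$, and $\Delta_Y\geq1$ correspond to an orbit which still follows $Y$, is drifting away from it, or has left it.

\begin{thm}\label{thm:main}
Let $\Gamma$ be arithmetic. For every $\eps>0$ there is $\kappa=\kappa(X,\eps)>0$ with the following property. Let $x_0\in X$, let $\rho>0$ be small enough in terms of $X$, $\eps$, and the injectivity radius of $x_0$, and let $T\geq\rho^{-5}$. Then $M=M(x_0,T,\rho)$ and $\Theta=\Theta(x_0,T,\rho)$ satisfy:
\begin{enumerate}
\item $\rho^{\eps}\min\{1,\Theta\}\leq M\leq C\min\{1,\Theta\}$, where $C$ depends only on $X$.
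\item If $\Theta\geq\rho^{-\eps}$, then $M\geq1-\rho^{\kappa}$.
\end{enumerate}
\end{thm}

Thus the orbit passes from occupying almost none of $X$ to occupying almost all of it as $\Theta$ goes from $\rho^\eps$ to $\rho^{-\eps}$. Neither~\eqref{eq:Theta} nor the exponent $5$ involves the spectral gap of $X$ or the field of definition of $\Gamma$. In the format of~\cite[Thm.~1.1]{LM}, we obtain the following.

\begin{cor}\label{cor:LM}
Let $\Gamma$ be arithmetic and $0<\eps<1/3$. There is $\kappa=\kappa(X,\eps)>0$ with the following property. Let $0<\delta<1/2$ and put
\[
A=\max\{\tfrac12+\tfrac{\delta}{6},\ \tfrac{5\delta}{3}\}.
\]
For $x_0\in X$ and $T$ large in terms of $X$, $\eps$, $\delta$, and the injectivity radius of $x_0$, one of the following is true.
\begin{enumerate}
\item $B_P(T^A).x_0$ comes within $T^{-\delta(1/3-\eps)}$ of every point outside a set of measure $T^{-\delta\kappa}$, and within $T^{-\delta\kappa}$ of every point of $X_{T^{-\delta\kappa}}$.
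\item Some periodic $H$-orbit $Y$ has $\vol(Y)\leq T^\delta$ and $d_X(x_0,Y)\leq T^{-1}$.
\end{enumerate}
\end{cor}

The theorem in~\cite{LM} gives the second half of~(1), with an unspecified $A=A(X)$. If $X$ contains a periodic orbit and $\delta$ is small, then the exponents $\frac13$ and $\frac12+\frac\delta6$ in the first half are both optimal; see~\S\ref{sec:proof}.

Theorem~\ref{thm:main} has two limitations. First, we expect part~(1) to hold for all $T\geq1$, with $\min\{1,T^2\rho^4,\Theta\}$ in place of $\min\{1,\Theta\}$. This would replace $5$ by the pigeonhole exponent $2$. We have not proved it: our closing lemma only detects returns that are close enough to force two traces to coincide. Second, we argue by compactness, and for some lattices we use the subspace theorem. Hence, unlike~\cite{LM}, we give no explicit value for the threshold on $\rho$, nor for $\kappa$.

\subsection*{The main proposition}
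Let $n\to\infty$, and consider a unit horocycle through $x_0$ expanded to length $2^{nt}$. In~\S\ref{sec:entropy} we define a Lipschitz function $I(t,s)$ such that a uniform part of this curve meets about $2^{nI(t,s)}$ local $H$-orbits that are $2^{-ns}$-separated. Call $(\lv,L)\in[0,\infty]^2$ \emph{admissible} if $\lv=\infty$, or if along a subsequence there are periodic orbits $Y_n$ with
\[
\tfrac1n\log_2\vol(Y_n)\to\lv\quad\text{and}\quad-\tfrac1n\log_2d_X(x_0,Y_n)\to L.
\]

\begin{propos}\label{prop:main}
For all $t\geq s\geq0$ there is an admissible pair $(\lv,L)$ with
\[
I(t,s)\geq\min\bigl\{3s,\ \tfrac{7}{25}(t+s),\ \lv+2(t+s-L)_+\bigr\}.
\]
\end{propos}

The plan, which goes from a closing lemma to large dimension and then to density, is that of~\cite{LM}. Here no step may lose anything in the exponents of~\eqref{eq:Theta}.

\begin{enumerate}
\item At very fine scales, all close returns are explained by a single periodic orbit. This gives a lower bound for $I$ there (\S\ref{sec:closing}).
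\item The bound is carried to coarser scales (\S\ref{sec:kakeya}). Projection theorems alone increase $I$ at rate at most $1$, whereas we need rate $2$. The extra unit comes from the fact that a local $H$-orbit determines the direction from which it was reached. Using the multilinear Kakeya inequality, we show that this can fail only when the local orbits are already spread as evenly as their number permits.
\item Projection theorems convert the bound for $H$-orbits into one for $P$-orbits (\S\ref{sec:proj}), and an averaging lemma turns full dimension into density (\S\ref{sec:density}).
\end{enumerate}

Restricted projections were brought into this subject in~\cite{LM,LMWY}. Our Proposition~\ref{prop:plank} is related to the multislicing estimates of~\cite{BH} and to the bounds of Maldague and Ortiz~\cite{MaO} for well-spaced sets. Its proof borrows the method of backward characteristics from the theory of conservation laws~\cite{Da}.

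\subsection*{Periodic orbits}
Letting $T\to\infty$ gives a sharp counterpart of~\cite[Thm.~1.3]{LM}.

\begin{cor}\label{cor:periodic}
Let $\Gamma$ be arithmetic and $\eps>0$. There is $\kappa>0$ such that each periodic orbit $Y$ of large enough volume comes within $\vol(Y)^{-1/3+\eps}$ of every point outside a set of measure $\vol(Y)^{-\kappa}$.
\end{cor}

The exceptional set cannot be removed. For $\Gamma=\SL_2(\mathbb Z)^2$, the integer matrices of prime determinant $p$ define an orbit of volume $\asymp p$. If $2\sqrt p$ is far from the integers, taking traces shows that this orbit misses a ball of radius $\asymp p^{-1/4}$. Such holes are familiar from the study of integer points on spheres~\cite{Sa}.

\section{Notation and preliminaries}\label{sec:notation}

Put
\[
a=\begin{pmatrix}\sqrt2&0\\0&1/\sqrt2\end{pmatrix},\qquad u_r=\begin{pmatrix}1&r\\0&1\end{pmatrix},
\]
regarded as elements of $H$. Write $\Lie(G)=\mathfrak h\oplus\mathfrak r$, where $\mathfrak h=\Lie(H)$ and $\mathfrak r$ is $i\,\sltwo$ or $\sltwo\oplus0$.

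We view $g\in G$ as a pair of matrices $(g_1,g_2)$, with $g_2=\bar g_1$ in the complex case. Then $H=\{g_1=g_2\}$. Let $W_0$ be $i\,\sltwo$ in the complex case and $\sltwo$ in the other. The group $G$ acts on $W=\R\one\oplus W_0$ by $g.w=g_1wg_2^{-1}$. The stabilizer of $\one$ is $H$, and its orbit is the quadric $\mathcal Q=\{\det=1\}$.

We identify the $H$-modules $W_0$ and $\mathfrak r$ with $\sltwo$. The element $a^m$ multiplies the elementary matrices $E_{12}$ and $E_{21}$ by $2^m$ and $2^{-m}$, and fixes the diagonal matrices. The stabilizer in $H$ of the line $\R E_{12}$ is $P$. For $f\in G$ put
\[
v(f)=f^{-1}.\one\in\mathcal Q,\qquad \ell(f)=f^{-1}.\R E_{12}\in\mathbb P(W).
\]
Thus $v$ parametrizes $H\backslash G$, and $(v,\ell)$ parametrizes $P\backslash G$.

\subsection*{Asymptotic conventions}
In \S\S\ref{sec:entropy}--\ref{sec:kakeya} all objects, including $x_0$, may depend on an integer $n$ which tends to infinity along a sequence. The space $X$ and real parameters such as $t,s,\sigma,\tau,\lambda$ are fixed. We write $A\ll B$ if $A\leq CB$ with $C$ independent of $n$. We write $A\la B$ if $A\leq2^{o(n)}B$, uniformly over the sets under discussion, and $A\approx B$ if $A\la B\la A$. A quantity is \emph{negligible} if it is $O(2^{-cn})$ for some $c>0$. A nonnegative quantity which is not negligible is $\ga1$ along a subsequence.

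An element $g\in G$ is \emph{tame} if $\|g\|\la1$. Since balls in $\Gamma$ grow polynomially in the norm, a set of tame elements of $\Gamma$ has cardinality $\la1$. The same holds for a set of tame lifts of one point of $X$.

\begin{lemma}\label{lem:local}
Let $f,\tilde f$ be tame, $s\geq0$, and $\|v(f)-v(\tilde f)\|\la2^{-ns}$. Then $\tilde f=hef$, where $h\in H$ is tame and $\|e-\one\|\la2^{-ns}$. The vector $f.v(\tilde f)-\one$ is at distance $\la2^{-2ns}$ from $W_0$. If also $d(\ell(f),\ell(\tilde f))\la2^{-ns}$, we may take $h\in P$.
\end{lemma}

\begin{proof}
We may assume $s>0$. The orbit map $G\to\mathcal Q$ is a submersion, so $f\tilde f^{-1}.\one=e^{-1}.\one$ with $e$ as stated. Hence $ef\tilde f^{-1}\in H$. The second claim holds because $W_0$ is tangent to $\mathcal Q$ at $\one$. For the third, use the orbit of $(\one,\R E_{12})$.
\end{proof}

\subsection*{Standard inputs}
Passing to a subgroup of finite index cannot increase $M$, and decreases $\Theta$ by at most a constant factor. In proving lower bounds we therefore assume that $\Gamma$ is torsion free, is a product if it is reducible, and lies in the group $\Gamma_0$ of norm one units of an order in a quaternion algebra over $K$. Here $K$ is a number field, or a product of two number fields in the reducible case; see~\cite{MR}. We use four known facts.

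\emph{Nondivergence}~\cite[Prop.~3.1]{LM}. For $k\geq C(1+|\log\inj(x)|)$,
\begin{equation}\label{eq:nondiv}
|\{r\in[0,1]:\inj(a^ku_rx)<\eta\}|\ll\eta^{1/2}.
\end{equation}
Also, by reduction theory, each $x$ has a lift of norm $\ll\inj(x)^{-C}$. Fix $X_{\rm cpt}=X_\eta$ with $\eta$ so small that the left side of~\eqref{eq:nondiv} is at most $0.01$.

\emph{Spectral gap of $X$}~\cite[\S2.4]{KM}, \cite{CHH}. There is $\kappa_0>0$ such that, if $\psi$ has mean zero and $\psi$ and its first derivatives along $\mathfrak h$ are $O(1)$, then
\begin{equation}\label{eq:gap}
|\langle\psi\circ u_r,\psi\rangle|\ll(1+|r|)^{-\kappa_0}.
\end{equation}

\emph{Spectral gap of periodic orbits}~\cite{JL,BB}. If $Y_0\subset G/\Gamma_0$ is periodic, then $\SO(2)\backslash Y_0$ is a congruence surface. Its Laplacian is at least $\frac14-(\frac7{64})^2$ on functions of mean zero.

\emph{Isolation}~\cite[\S\S10, 17]{EMV}, \cite[App.~B]{EMMV}; see also~\cite{MO}. If $x$ lies in a fixed compact set, $0\neq w\in\mathfrak r$, and both $x$ and $\exp(w)x$ lie on periodic orbits of volume at most $R$, then
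\begin{equation}\label{eq:isolation}
\|w\|\gg R^{-C}.
\end{equation}

\section{Entropy along the orbit}\label{sec:entropy}

Let $x_0\in X_{\rm cpt}$. Our probability space is $[0,1]$ with Lebesgue measure. For $t\geq0$ and $k=\lfloor nt\rfloor$, let $r_t$ be $r$ truncated to $k$ binary digits. Let $f_t$ be a lift of $a^ku_{r_t}x_0$ of minimal norm, chosen as a function of $r_t$. Put $v_t=v(f_t)$ and $\ell_t=\ell(f_t)$.

For $t'=t+\tau$, let $m=\lfloor nt'\rfloor-k$ and $\hat r=2^k(r-r_t)$. The variable $\hat r$ is uniform on $[0,1]$ and independent of $r_t$. Define
\begin{equation}\label{eq:gamma}
\gamma_{t,t'}=f_{t'}^{-1}a^mu_{2^k(r_{t'}-r_t)}f_t=f_{t'}^{-1}u_{O(1)}a^mu_{\hat r}f_t\in\Gamma.
\end{equation}
Then $(v_{t'},\ell_{t'})=\gamma_{t,t'}.(v_t,\ell_t)$. We write $[v]_s$ for the dyadic cube of side $2^{-\lfloor ns\rfloor}$ containing $v\in W$. We define $[\ell]_s$ in the same way, after embedding $\mathbb P(W)$ in a Euclidean space.

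\subsection*{Regular events}
We use a standard uniformization; compare~\cite{KS}. An event $\Ev$ is \emph{large} if $|\Ev|\ga1$. To \emph{shrink} $\Ev$ means to pass to a subsequence of $n$ and a large subset. A discrete variable $Z$ has \emph{entropy} $\Ent(Z)$ on $\Ev$ if
\[
\#Z(\Ev')\approx2^{n\Ent(Z)}\quad\text{for every shrinking $\Ev'$ of $\Ev$.}
\]
Entropies, once defined, are unchanged by shrinking.

\begin{lemma}\label{lem:uniform}
Let $\Ev$ be large, and consider countably many variables, each taking $2^{O(n)}$ values on $\Ev$. After shrinking, they all have entropies. For finitely many of them, a further shrinking ensures that
\begin{equation}\label{eq:uniform}
|\Ev\cap\{Z=z\}|\approx|\{Z=z\}|\approx2^{-n\Ent(Z)}\qquad\text{for all }z\in Z(\Ev).
\end{equation}
\end{lemma}

\begin{proof}
For one variable, discard the atoms of measure less than $|\Ev|/(2\#Z(\Ev))$. Sort the others into $O(n)$ classes by the dyadic size of their measure, and keep the class which meets $\Ev$ most. Along a subsequence $Z$ then has an entropy. A diagonal argument handles countably many variables.

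Now take $p$ variables with entropies. For $\eta>0$, the atoms of $Z$ of measure at least $2^{-n(\Ent(Z)-\eta)}$ meet $\Ev$ in a negligible set, by the definition of entropy. Remove them, letting $\eta\to0$ slowly. Then repeatedly delete any atom which meets the remaining set in measure less than $|\Ev|/(4p\,\#Z(\Ev))$. This removes measure at most $|\Ev|/4$, and~\eqref{eq:uniform} follows.
\end{proof}

We shrink without comment whenever a new variable or tuple of variables appears. By~\eqref{eq:uniform}, $\Ent$ is a limit of normalized Shannon entropies. Hence $\Ent(Z'|Z)=\Ent(Z',Z)-\Ent(Z)$ obeys the usual inequalities. We say that $Z$ \emph{determines} $Z'$ if $Z'$ takes $\la1$ values on each set $\Ev\cap\{Z=z\}$. In that case $\Ent(Z'|Z)=0$.

By~\eqref{eq:nondiv}, any large event can be shrunk so that $f_t$ is tame on it, uniformly for $t\leq n$. Shrink it further so that
\[
J(t,s,\sigma)=\Ent([v_t]_s,[\ell_t]_\sigma),\qquad I(t,s)=J(t,s,0)=\Ent([v_t]_s)
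\]
exist for rational parameters. The element $\gamma_{t,t+\tau}$ has norm $\la2^{n\tau/2}$. So it takes $\la2^{Cn\tau}$ values and distorts distances by a factor $\la2^{Cn\tau}$. It follows that $I$ and $J$ exist for all nonnegative real parameters and are Lipschitz. We call such an event \emph{regular}. All assertions about $I$ and $J$, including Proposition~\ref{prop:main}, refer to an arbitrary regular event.

\begin{lemma}\label{lem:basic}
Let $t'=t+\tau$ and $\gamma=\gamma_{t,t'}$.
\begin{enumerate}
\item Given $r_t$, each value of $\gamma$ is taken on $\Ev$ with conditional probability $\la2^{-n\tau}$. Thus $\Ent(\gamma|Z)\geq\tau$ if $Z$ is a function of $r_t$. If $\tau\leq s$, then $\Ent(\gamma\mid[v_t]_s)=\tau$.
\item The pair $(\gamma,[\ell_t]_\sigma)$ determines $[\ell_{t'}]_{\sigma+\tau}$. If $\sigma+\tau\leq s$, then the pair $([v_{t'}]_s,[\ell_{t'}]_{\sigma+\tau})$ determines $\gamma$ and $[\ell_t]_\sigma$.
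\item We have $I(t,0)=0$ and $0\leq\partial_sJ\leq3$. For $\tau\leq s$,
\[
J(t,s,\tau)\leq I(t,s)+\tau\quad\text{and}\quad I(t+\tau,s)\leq I(t,s)+2\tau.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
A tilde marks a second point of $\Ev$.

(1) By~\eqref{eq:gamma}, $r_t$ and $\gamma$ confine $\hat r$ to an interval of length $\la2^{-m}$. On an atom of $[v_t]_s$ we have $f_t=hef^*$ with $f^*$ fixed, as in Lemma~\ref{lem:local}. The element $g=a^mu_{\hat r}h\in H$ has norm $\la2^{m/2}$, so $geg^{-1}$ is tame when $\tau\leq s$. Hence $\gamma$ is a tame element times $gf^*$. The elements of $H$ of norm at most $R$ are covered by $O(R^2)$ right translates of a compact set. So $\gamma$ takes $\la2^m$ values on the atom.

(2) Suppose that $\gamma=\tilde\gamma$ and $[\ell_t]_\sigma=[\tilde\ell_t]_\sigma$. Let $z$ be a unit vector in $\tilde\ell_t$. Then $\|\gamma.z\|\approx2^m$, while~\eqref{eq:gamma} shows that $\gamma.z$ is at distance $\la2^{-n\sigma}$ from $\ell_{t'}$. This gives the first claim.

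For the second, write $\tilde f_{t'}=pef_{t'}$ with $p\in P$ tame and $\|e-\one\|\la2^{-n(\sigma+\tau)}$. Conjugating by $a^{-m}$ gives $\tilde f_t\tilde\gamma^{-1}=p'e'f_t\gamma^{-1}$, with $p'\in P$ tame and $\|e'-\one\|\la2^{-n\sigma}$. So $\tilde\gamma^{-1}\gamma$ is tame, and if it is trivial then $d(\ell_t,\tilde\ell_t)\la2^{-n\sigma}$.

(3) The quadric has dimension $3$. Given $[v_t]_s$, the line $\ell_t$ is at distance $\la2^{-ns}$ from the curve $(f^*)^{-1}H.\R E_{12}$. Finally, the singular values of $\gamma$ on $W$ are $\approx2^m,1,1,2^{-m}$, so $\gamma$ maps a cube into $\la2^m$ cubes of the same size. Now use~(1).
\end{proof}

\section{From full dimension to density}\label{sec:density}

Call $(t,s)$ \emph{full} if $J(t,s,s)\geq4s$ for every regular event along every subsequence.

\begin{propos}\label{prop:density}
Let $s>0$ and $0<\eta<t-s$. Suppose that $(t',s')$ is full whenever $0\leq s'\leq s+\eta$ and $t'-s'\geq t-s-\eta$. Then $1-M(x_0,C2^{nt/2},2^{-ns})$ is negligible, where $C$ is absolute.
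\end{propos}

For $\eta>0$ put
\[
\mathsf B=\{pe:p\in P,\ \|p-\one\|\leq2^{-n\eta},\ \|e-\one\|\leq2^{-n(s+\eta)}\}.
\]
This set has Haar measure $\asymp2^{-n(4s+6\eta)}$. For every regular event,
\begin{equation}\label{eq:volume}
m_X\Bigl(\bigcup_{r\in\Ev}\mathsf B\,a^{\lfloor nt\rfloor}u_rx_0\Bigr)\ga2^{n(J(t,s,s)-4s-6\eta)}.
\end{equation}
Indeed, choose one $r$ for each value of $([v_t]_s,[\ell_t]_s)$, and the lift $f=u_{O(1)}f_t$ of the corresponding point. On $\mathsf Bf$ the pair $(v,\ell)$ varies by $\la2^{-ns}$. So these sets overlap $\la1$ times, first in $G$ and then in $X$.

Let $\Cl(s)$ be the class of smooth functions on $X$ which are $O(1)$, and whose derivatives are $O(1)$ along $\Lie(P)$ and $O(2^{ns})$ along $\Lie(G)$. Put
\[
\Av_k\varphi(x)=\int_0^1\varphi(a^ku_rx)\,dr,\qquad N_t(\varphi)=\Av_{\lfloor nt\rfloor}\varphi(x_0).
\]
Note that $\Av_k\Av_j\varphi=\Av_{k+j}\varphi+O(2^{-k}\|\varphi\|_\infty)$.

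\begin{lemma}\label{lem:test}
If $(t,s)$ is full, $\Phi\in\Cl(s)$, and $\|\Phi\|_2$ is negligible, then $N_t(\Phi)$ is negligible.
\end{lemma}

\begin{proof}
Otherwise, along a subsequence, $|\Phi(a^{\lfloor nt\rfloor}u_rx_0)|\ga1$ on a large event, which we may take to be regular. Translation by $\mathsf B$ changes $\Phi$ by $O(2^{-n\eta})$. So~\eqref{eq:volume} gives $\|\Phi\|_2^2\ga2^{-6n\eta}$ for every $\eta>0$, a contradiction.
\end{proof}

The next lemma rests on velocity averaging~\cite{GLPS}.

\begin{lemma}\label{lem:average}
Let $\varphi\in\Cl(s)$ and $j=n\tau+O(1)$.
\begin{enumerate}
\item $\Av_j\varphi\in\Cl(s+\tau)$, and its derivatives along $\mathfrak h$ are $O(1+2^{n(s-\tau)})$.
\item If $0<\tau<1/2$ and $s\geq10\tau$, there is $\varphi'\in\Cl(s-\tau+\tau^2)$, with the same integral as $\varphi$, such that $\|\Av_j\varphi-\varphi'\|_2$ is negligible.
\end{enumerate}
\end{lemma}

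\begin{proof}
(1) The derivative of $\varphi(a^ju_rx)$ along $z$ is the derivative of $\varphi$ along $\Ad(a^ju_r)z$, which is $O(2^{ns+j})$. Let $z\in\mathfrak h$. The upper triangular nilpotent part of $\Ad(u_r)z$ contributes $O(1)$, after integration by parts in $r$. The diagonal part contributes $O(1)$. The remaining part contributes $O(2^{ns-j})$, and it vanishes if $z\in\Lie(P)$.

(2) Put $R=2^{-n(s-\tau)}$, $R_1=2^{-n\tau^2/2}R$, and $R_2=2^{-n\tau^2}R$. Let $\chi$ be a smooth probability density on the unit ball of $\mathfrak r$, and set
\[
\varphi'(x)=\int\Av_j\varphi(\exp(R_2w)x)\chi(w)\,dw.
\]
Since $H$ normalizes $\mathfrak r$, a change of variables and~(1) show that $\varphi'\in\Cl(s-\tau+\tau^2)$. It suffices to show that $\|\Av_j\varphi\circ\exp(w)-\Av_j\varphi\|_2$ is negligible for $w\in\mathfrak r$ with $\|w\|\leq R_2$.

Fix $x$. For $z\in\mathfrak r$, let $F_r(z)=\varphi(a^ju_r\exp(z)x)$ if $\|z\|\leq R$, and let $F_r(z)=0$ otherwise. Normalize Lebesgue measure so that this ball has measure $1$. Displacements of size $O(R^2)$ have a negligible effect on $\varphi\circ a^j$, so we may treat $\exp$ as a homomorphism on the ball. The derivative of $\varphi\circ a^j$ along $E_{21}\in\mathfrak r$ is $O(1/R)$. Hence, up to a negligible error in $L^2$, $F_r$ equals its average over a segment of length $R_1$ in the direction $e_r=\Ad(u_{-r})E_{21}$.

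For a frequency $\xi$, the function $\xi\cdot e_r$ is a quadratic polynomial in $r$ of norm $\asymp\|\xi\|$. Therefore
\[
|e^{i\xi\cdot w}-1|^2\int_0^1\min\{1,|R_1\xi\cdot e_r|^{-2}\}\,dr\ll(R_2\|\xi\|)^{1/2}(R_1\|\xi\|)^{-1/2}.
\]
By Plancherel and Cauchy--Schwarz, $\int_0^1(F_r(\cdot+w)-F_r)\,dr$ has negligible $L^2$ norm. Integrating over $x$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:density}]
Take a smooth function with values in $[0,1]$ and derivatives $O(2^{ns})$, which vanishes on $B_P(C2^{nt/2}).x_0$ and equals $1$ outside its $2^{-ns}$-neighborhood. Convolve it with a fixed smooth probability density on $P$, supported near $\one$. The result $\varphi_0\in\Cl(s)$ satisfies $N_t(\varphi_0)=0$ and $\int\varphi_0\geq1-M$.

Fix $\tau$ small in terms of $s$ and $\eta$. Put $t_i=t-i\tau$ and $s_i=s-i(\tau-\tau^2)$, and let $p$ be the first index with $s_p<10\tau$. Then $t_i-s_i\geq t-s-2s\tau$ for $i\leq p$. Lemma~\ref{lem:average} successively produces $\varphi_i\in\Cl(s_i)$ with the same integral. Lemma~\ref{lem:test} at the full pair $(t_{i+1},s_i+\tau)$ shows that $N_{t_i}(\varphi_i)-N_{t_{i+1}}(\varphi_{i+1})$ is negligible.

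Finally, let $j=10n\tau+O(1)$ and $k=n\tau+O(1)$. The function $\psi=\Av_j\varphi_p-\int\varphi_0$ has bounded derivatives along $\mathfrak h$. By~\eqref{eq:gap},
\[
\|\Av_k\psi\|_2^2=\int_0^1\!\!\int_0^1\langle\psi\circ u_{2^k(r-r')},\psi\rangle\,dr\,dr'
\]
is negligible. Apply Lemma~\ref{lem:test} to $\Av_k\psi$ at the full pair $(t_p-11\tau,21\tau)$. It shows that $N_{t_p}(\varphi_p)-\int\varphi_0$ is negligible. Hence so is $\int\varphi_0$.
\end{proof}

\section{Restricted projections}\label{sec:proj}

The main result of this section is the following.

\begin{propos}\label{prop:plank}
The function $I(t,s)$ is nondecreasing in $t$. For $0\leq\tau\leq s$,
\[
J(t+\tau,s,\tau)\geq\tau+\min_{|y-s|\leq\tau}\bigl\{I(t,y)+(s+\tau-y)+(s-y)_+\bigr\}.
\]
\end{propos}

For $g\in H$ and $w\in\sltwo$, put
\[
\pi^1_g(w)=(\Ad(g)w)_{12},\qquad\pi^2_g(w)=\bigl((\Ad(g)w)_{12},(\Ad(g)w)_{11}\bigr).
\]
Up to an invertible linear map, each depends only on the direction of the first row of $g$. The maps $\pi^1_{u_r}$ and $\pi^2_{u_r}$ are the projections to the tangent lines and osculating planes of a moment curve.

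\begin{thm}\label{thm:proj}
Let $j\in\{1,2\}$, $0<\alpha\leq3$, and $\eps>0$. There is $\eta>0$ such that the following holds for small $\delta$. Let $\nu$ be a finitely supported probability measure on the unit ball of $\sltwo$, which gives mass at most $\delta^{-\eta}b^\alpha$ to every ball of radius $b\geq\delta$. Then
\[
\nu\{w':\|\pi^j_k(w'-w)\|\leq\delta\}\leq\delta^{\min\{\alpha,j\}-\eps}
\]
for all $(w,k)\in\sltwo\times\SO(2)$ outside a set of $\nu\times{\rm Haar}$ measure $\delta^\eta$.
\end{thm}

The case $j=1$ is due to K\"aenm\"aki, Orponen, and Venieri~\cite{KOV}, in the form given in~\cite[Thm.~B.1]{LM}. The case $j=2$ is due to Gan, Guo, Guth, Harris, Maldague, and Wang~\cite{G6}. For the discretized statement in both cases, see Gan, Guo, and Wang~\cite[Thm.~2.1]{GGW}. The version with the factor $\delta^{-\eta}$ follows from the version with a bounded constant: reduce to $\alpha<j$, and tile the unit cube with copies of $\nu$ contracted by $\delta^\eta$.

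\begin{lemma}\label{lem:proj}
Suppose that $J(t,\cdot,\sigma)$ has derivative $\alpha$ at $s_0>0$. Let $|s-s_0|\leq\lambda\leq\tau$, and put $Z=([v_t]_s,[\ell_t]_\sigma)$, $\gamma=\gamma_{t,t+\tau}$, and $v'=v_{t+\tau}$. As $\lambda\to0$, uniformly in $s$ and $\tau$,
\begin{align}
\Ent([v']_{s-\tau+\lambda}\mid Z,\gamma)&\geq\min\{\alpha,1\}\lambda-o(\lambda)\qquad\text{if }\tau\leq s,\label{eq:p1}\\
\Ent([v_t]_{s+\lambda}\mid Z,\gamma,[v']_{s+\lambda})&\leq(\alpha-2)_+\lambda+o(\lambda).\label{eq:p2}
\end{align}
\end{lemma}

\begin{proof}
The case $\alpha=0$ is trivial. Fix $\eps>0$, let $\eta$ be as in Theorem~\ref{thm:proj}, and fix an integer $q>10/\eta$. Arrange~\eqref{eq:uniform} for the variables $Z_i=([v_t]_{s+i\lambda/q},[\ell_t]_\sigma)$, $0\leq i\leq q$. Let $\Ev^+\supset\Ev$ be the set of all $r$ which have the same $r_t$ as some point of $\Ev$. Then~\eqref{eq:uniform} holds for these variables on $\Ev^+$ too.

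Consider an atom of $Z$ in $\Ev^+$. On it write $f_t=hef^*$ as in Lemma~\ref{lem:local}, with $f^*$ fixed, and let $w$ be the $W_0$-component of $f^*.v_t$. Let $\nu$ be the law of $w$ on the atom, dilated by a factor $\approx2^{ns}$ so as to lie in the unit ball. If $\lambda$ is small, differentiability and~\eqref{eq:uniform} show that $\nu$ satisfies the hypothesis of Theorem~\ref{thm:proj} for any $\delta\approx2^{-n\lambda}$.

Both $h$ and $w$ are functions of $r_t$. Given $r_t$, the direction of the first row of $g=u_{\hat r}h$ has density $\la1$. Hence the set of $r$ for which $(w,g)$ is exceptional is negligible. We remove it from $\Ev$.

Take two points of $\Ev$ with the same $Z$ and $\gamma$. By~\eqref{eq:gamma} and Lemma~\ref{lem:local}, the difference $v'-\tilde v'$ is the image under a tame element of
\[
a^mg.(w-\tilde w+z),\qquad\text{where }\|z\|\la2^{-2ns}.
\]
Consequently, $\|\pi^j_g(w-\tilde w)\|\la2^{-n(s+\lambda)}$ holds for $j=1$ if the points have the same $[v']_{s-\tau+\lambda}$. It holds for $j=2$ if they have the same $[v']_{s+\lambda}$.

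By the case $j=1$ and Lemma~\ref{lem:basic}(1), the atoms of $(Z,\gamma,[v']_{s-\tau+\lambda})$ in $\Ev$ have measure $\la2^{-n(\Ent(Z)+\tau)}\delta^{\min\{\alpha,1\}-\eps}$. Since $\Ent(\gamma|Z)\leq\tau$, this gives~\eqref{eq:p1}. Each atom of $Z_q$ has relative measure $\approx2^{-n(\Ent(Z_q)-\Ent(Z))}$ in its atom of $Z$. So the case $j=2$ bounds the left side of~\eqref{eq:p2} by
\[
\Ent(Z_q)-\Ent(Z)-(\min\{\alpha,2\}-\eps)\lambda.
\]
As $\Ent(Z_q)-\Ent(Z)=\alpha\lambda+o(\lambda)$, the lemma follows.
\end{proof}

\begin{lemma}\label{lem:transport}
Write $\alpha(t,s,\sigma)=\partial_sJ(t,s,\sigma)$, and let $s,\tau>0$. Whenever both sides are defined,
\begin{align}
\alpha(t+\tau,s-\tau,\sigma')&\geq\min\{\alpha(t,s,\sigma),1\}&&\text{if }\tau<s,\ \sigma'\leq\sigma+\tau,\label{eq:t1}\\
\alpha(t+\tau,s+\tau,\sigma+\tau)&\leq\max\{\alpha(t,s,\sigma),2\}&&\text{if }\sigma\leq s.\label{eq:t2}
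\end{align}
\end{lemma}

\begin{proof}
Keep the notation of Lemma~\ref{lem:proj}. The pair $(Z,\gamma)$ determines $[v']_{s-\tau}$ and $[\ell_{t+\tau}]_{\sigma'}$. So~\eqref{eq:t1} follows from~\eqref{eq:p1}.

The pair $([v']_{s+\tau},[\ell_{t+\tau}]_{\sigma+\tau})$ determines $Z$, $\gamma$, and $[v']_{s+\lambda}$. Given this pair, the entropy of $[v_t]_{s+\lambda}$ is therefore bounded by~\eqref{eq:p2}. Once $\gamma$ and $[v_t]_{s+\lambda}$ are also fixed, the coordinates of $f_{t+\tau}.(v'-\tilde v')$ along $E_{21}$ and $\one$ are $\la2^{-n(s+\tau+\lambda)}$. Two coordinates remain, so $[v']_{s+\tau+\lambda}$ takes $\la2^{2n\lambda}$ values. This proves~\eqref{eq:t2}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:plank}]
Suppose that $\sigma<s$ and that $\alpha=\alpha(t,s,\sigma)$ exists. For small $\tau$, put $Z'=([\ell_t]_\sigma,\gamma_{t,t+\tau},[v_{t+\tau}]_s)$. By Lemma~\ref{lem:basic}(2),
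\[
J(t+\tau,s,\sigma+\tau)=\Ent(Z')=\Ent(Z',[v_t]_s)-\Ent([v_t]_s\mid Z').
\]
Take $\lambda=\tau$. By Lemma~\ref{lem:basic}(1) and~\eqref{eq:p1}, the first term is at least $J(t,s,\sigma)+\tau+\min\{\alpha,1\}\tau-o(\tau)$. Since $Z'$ determines $[v_t]_{s-\tau}$, the estimate~\eqref{eq:p2} at scale $s-\tau$ bounds the second by $(\alpha-2)_+\tau+o(\tau)$.

Now fix $t$, and put $U(\theta,y)=J(t+\theta,y,\theta)-\theta$ for $0\leq\theta\leq y$. We have shown that almost everywhere
\[
\partial_\theta U\geq\min\{\alpha,1,3-\alpha\},\qquad\text{where }\alpha=\partial_yU.
\]
In particular $U(\tau,s)\geq U(0,s)$. With Lemma~\ref{lem:basic}(3), this shows that $I$ is nondecreasing in $t$.

By Fubini's theorem, the following applies to almost every $(\theta,y)$. If $\alpha<1$ there, then~\eqref{eq:t1} gives $\alpha<1$ almost everywhere on the segment from $(0,y+\theta)$ to $(\theta,y)$. On this segment $\partial_\theta U-\partial_yU\geq0$, so
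\[
U(\theta,y)\geq U(0,y+\theta).
\]
If $\alpha>2$ there, then~\eqref{eq:t2} gives $\alpha>2$ almost everywhere on the segment from $(0,y-\theta)$ to $(\theta,y)$. On this segment $\partial_\theta U+\partial_yU\geq3$, so
\[
U(\theta,y)\geq U(0,y-\theta)+3\theta.
\]

For almost every $s>\tau$, let $\theta$ be the essential supremum of the times in $[0,\tau]$ at which $\partial_yU(\cdot,s)\notin[1,2]$, with $\theta=0$ if these form a null set. By continuity, one of the last two inequalities holds at $(\theta,s)$. Moreover $U(\tau,s)\geq U(\theta,s)+\tau-\theta$. This is the required bound, with $y=s\pm\theta$. It extends to all $s\geq\tau$ by continuity.
\end{proof}

\section{A closing lemma}\label{sec:closing}

We now use arithmeticity to bound $I$ at fine scales.

\begin{propos}\label{prop:closing}
One of the following is true.
\begin{enumerate}
\item $I(t,2t)\geq t$ for all $t$.
\item For every $c>0$ there is an admissible pair $(\lv,L)$ such that
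\[
I(t,s)\geq\min\{s-c,\ \tfrac79t,\ \lv+2(t+s-L)_+\}\qquad\text{for all $t\leq c$ and $s\geq0$.}
\]
\end{enumerate}
\end{propos}

\begin{lemma}\label{lem:traces}
The lattice $\Gamma$ is of one of two types.
\begin{enumerate}
\item[(I)] For $g\in\Gamma$, either $\tr g_1=\tr g_2$ or $|\tr g_1-\tr g_2|\gg1$.
\item[(II)] For $g\in\Gamma$, either $\tr g_1=\tr g_2\in[-2,2]$ or $|\tr g_1-\tr g_2|\gg_\eps\|g\|^{-1-\eps}$ for all $\eps>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
There are homomorphisms $\iota_1,\iota_2:K\to\C$ such that the reduced trace $\beta$ of $g$ satisfies $\iota_i(\beta)=\tr g_i$. It is an algebraic integer, and $\iota(\beta)\in[-2,2]$ for every other homomorphism $\iota$. The set $F=\{\iota_1=\iota_2\}\subset K$ is a field, and exactly $[K:F]$ homomorphisms agree with $\iota_1$ on $F$.

Suppose that $[K:F]=2$, and let $\beta'$ be the conjugate of $\beta$ over $F$. Then $(\beta-\beta')^2$ is an integer of $F$. One of its conjugates is $(\tr g_1-\tr g_2)^2$, and the others have absolute value at most $16$. Taking the norm gives~(I).

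Suppose that $[K:F]\geq3$. If $\beta\in F$, a third homomorphism shows that $\tr g_1\in[-2,2]$. It remains to see that only finitely many $\beta$ satisfy $0<|\iota_1(\beta)-\iota_2(\beta)|\leq\|\beta\|^{-1-\eps}$. Consider a rational subspace of $K$ on which $\iota_1\neq\iota_2$. Choose a basis of linear forms on it consisting of $\iota_1-\iota_2$ and some of the $\iota\neq\iota_2$. At a solution, the product of these forms is $\ll\|\beta\|^{-\eps}$. By Schmidt's subspace theorem~\cite{Sch}, the solutions in this subspace lie in finitely many smaller ones. Induction on the dimension gives~(II).
\end{proof}

\subsection*{Collisions}
Fix $s>t$ and put $k=\lfloor nt\rfloor$. Say that $r,\tilde r\in\Ev$ \emph{collide} if they have the same $[v_t]_s$. In the formulas below they are truncated to $k$ digits. Write $\tilde f_t=hef_t$ as in Lemma~\ref{lem:local}, and put
\begin{equation}\label{eq:collision}
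g=f_0\,\tilde\gamma_{0,t}^{-1}\gamma_{0,t}\,f_0^{-1}=u_{-\tilde r}\,a^{-k}he\,a^ku_r.
\end{equation}
Then $\|g\|\la2^{nt}$. The matrix $D=h(e_1-e_2)$ has norm $\la2^{-ns}$, and
\[
g_1-g_2=u_{-\tilde r}\begin{pmatrix}D_{11}&2^{-k}D_{12}\\2^kD_{21}&D_{22}\end{pmatrix}u_r.
\]
This has trace $D_{11}+D_{22}+2^kD_{21}(r-\tilde r)$. Hence
\begin{equation}\label{eq:trace}
|\tr g_1-\tr g_2|\la2^{n(t-s)},
\end{equation}
and if the two traces are equal, then
\begin{equation}\label{eq:gain}
\|g_1-g_2\|\la2^{-ns}/|r-\tilde r|.
\end{equation}
For $g\in G$ put $g^\pm=\frac12(g_1\pm g_2)$. The matrix $g^+$ is real.

\begin{lemma}\label{lem:planar}
Let $\Lambda$ be a linear form of norm $\asymp1$ on real $2\times2$ matrices. After shrinking $\Ev$, the following holds for every $r\in\Ev$. The set of $\tilde r\in\Ev$ which collide with $r$ and satisfy $|\Lambda(g^+)|\leq2$ has measure $\la2^{-nt}$.
\end{lemma}

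\begin{proof}
We have $\Lambda(u_{-\tilde r}E_{21}u_r)=A(r)+B(r)\tilde r$, where $(A,B)$ is an affine map of norm $\asymp1$. After shrinking, $|A(r)|+|B(r)|\ga1$ on $\Ev$. By~\eqref{eq:collision}, the points $\tilde r$ in question satisfy
\[
2^k|h_{21}|\,|A(r)+B(r)\tilde r|\la1.
\]
Sort them into classes $|h_{21}|\approx2^{-j}$, $0\leq j\leq k$, putting all smaller values in the class $j=k$. The class $j$ lies in an interval of length $\la2^{j-k}$.

Take two points $r',r''$ of this class. They collide with each other, through an element $h'e'$ with $|h'_{21}|\la2^{-j}$. Conjugating the corresponding element~\eqref{eq:collision} by $a^{k-j}u_{r'}$ gives
\[
u_{2^{k-j}(r'-r'')}\,a^{-j}h'e'a^j.
\]
This element is tame, and it fixes the point $a^{k-j}u_{r'}x_0$, which has a tame lift. So $\gamma_{0,t}$ takes $\la1$ values on each class. Now apply Lemma~\ref{lem:basic}(1).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:closing}]
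Let $\Gamma$ be of type~(II), and let $s>2t$. By~\eqref{eq:trace}, every collision satisfies $|\tr g^+|\leq2$. Lemma~\ref{lem:planar} gives $I(t,s)\geq t$, and~(1) follows by continuity.

From now on $\Gamma$ is of type~(I). It suffices to prove~(2) for $t<c<s$. Put
\[
\Sigma=\{g\in f_0\Gamma f_0^{-1}:\|g\|\leq2^{nc},\ \|g_1-g_2\|\leq2^{-nc}/n\}.
\]
By~\eqref{eq:trace} and~\eqref{eq:gain}, for every $\eta>0$ and large $n$,
\begin{equation}\label{eq:far}
\text{every collision with $|r-\tilde r|\geq2^{-n(s-c-\eta)}$ has $g\in\Sigma$.}
\end{equation}
Let $X_g$ be the traceless part of $g^+$. If the $X_g$, $g\in\Sigma$, do not span $\sltwo$, then some $\Lambda$ vanishes on all these $g^+$. Lemma~\ref{lem:planar} and~\eqref{eq:far} then give $I(t,s)\geq\min\{s-c,t\}$, and we take $\lv=\infty$. So assume that they span.

\smallskip
\emph{A common fixed vector.} For $g,g'\in\Sigma$, property~(I) shows that the two traces agree for each of $g$, $g'$, and $gg'$. Thus $g^-\in W_0$, and
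\[
\tr(X_g\,g'^-)+\tr(g^-X_{g'})=0.
\]
It follows that $X_g\mapsto g^-$ extends to a linear map $\sltwo\to W_0$ which is skew for the trace form. Hence there is $z\in W_0$ with $2g^-=[z,X_g]$ for all $g\in\Sigma$. Then
\[
g_1(\one+z)-(\one+z)g_2=2g^-+[X_g,z]+\tr(g^-z)\one=0,
\]
so $\Sigma$ fixes $\one+z$.

Pass to a subsequence along which $-\frac1n\log_2\|z\|\to L\in[-\infty,\infty]$. Put $w_t=\gamma_{0,t}f_0^{-1}.(\one+z)$. Collisions in $\Sigma$ preserve $w_t$, so~\eqref{eq:far} and~\eqref{eq:uniform} give
\begin{equation}\label{eq:withw}
I(t,s)\geq\min\{s-c,\ \Ent([v_t]_s,w_t)\}.
\end{equation}
After shrinking, $|\pi^1_{u_r}(z)|\ga\|z\|$ on $\Ev$. Then $w_t-v_t=f_t^{-1}u_{O(1)}a^ku_r.z$ has norm $\approx2^{nt}\|z\|$ and is at distance $\la\|z\|$ from $\ell_t$. So $([v_t]_s,w_t)$ determines $[\ell_t]_\lambda$, where
\[
\lambda=\min\{t,(t+s-L)_+\}.
\]
By Lemma~\ref{lem:basic} it also determines $\gamma_{t-\lambda,t}$, and hence $w_{t-\lambda}$. Therefore
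\begin{equation}\label{eq:two}
\Ent([v_t]_s,w_t)\geq\max\{J(t,s,\lambda),\ \lambda+\Ent(w_{t-\lambda})\}.
\end{equation}
If $L\leq c$, then $\lambda=t$ and we are done, with $\lv=\infty$. Assume that $L>c$.

\smallskip
\emph{The periodic orbit.} Choose $e_0\in G$ with $\|e_0-\one\|\ll\|z\|$ and $e_0.(\one+z)\in\R\one$. Put $y_0=e_0x_0$. The set $e_0\Sigma e_0^{-1}$ lies in $H$ and fixes $y_0$. It is not commutative, since its traceless parts span a space of dimension $3$. As $\Gamma$ is arithmetic and torsion free, $Y=Hy_0$ is periodic~\cite[Lemma~6.2]{LM}. Along a subsequence $\frac1n\log_2\vol(Y)\to\lv$. We claim that
\begin{equation}\label{eq:growth}
\Ent(w_t)\geq\min\{\lv,\tfrac79t\}\qquad\text{for }t\leq c.
\end{equation}

Let $S$ be the congruence surface attached to the image of $Y$ in $G/\Gamma_0$. Its area is $\asymp\vol(Y)$. Since $t<L$, the point $a^ku_ry_0$ has a tame lift $f$ with $v(f)$ a fixed multiple of $w_t$. Thus points with the same $w_t$ differ by a tame element of $H$. Let $\Omega\subset S$ be a neighborhood, of large constant radius, of the image of $\{a^ku_ry_0:r\in\Ev\}$. It follows that $\Omega$ has area $\la2^{n\Ent(w_t)}$.

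Let $\psi$ be the indicator of a small disc of fixed radius about the image of $y_0$. Let $\psi_k$ be its average over circles of radius $k\log2$. The spectral gap of $S$ and the standard bound for spherical functions give
\[
\|\psi_k\|_{L^2(S)}^2\ll\vol(Y)^{-1}+(1+k)^2\,2^{-25k/32}.
\]
In the hyperbolic plane, the points $a^ku_r$ stay within bounded distance of the circle of radius $k\log2$, at an angle which is bi-Lipschitz in $r$. So $\int_\Omega\psi_k\gg|\Ev|\ga1$. Cauchy--Schwarz now gives~\eqref{eq:growth}, because $\frac{25}{32}>\frac79$.

\smallskip
\emph{Conclusion.} From~\eqref{eq:withw}, \eqref{eq:two}, and~\eqref{eq:growth} we first obtain
\begin{equation}\label{eq:slope1}
I(t,s)\geq\min\{s-c,\ \tfrac79t,\ \lv+(t+s-L)_+\}.
\end{equation}
This is trivially true for $s\leq c$ as well. The same inequalities prove the bound in~(2) if $\lambda=0$ or $\lambda=t$. Otherwise $\lambda=t+s-L$, and Proposition~\ref{prop:plank} gives
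\[
J(t,s,\lambda)\geq\lambda+\min_{|y-s|\leq\lambda}\{I(t-\lambda,y)+s+\lambda-y\}.
\]
By~\eqref{eq:slope1}, $I(t-\lambda,y)\geq\min\{y-c,\frac79(t-\lambda),\lv+(y-s)_+\}$. Thus
\[
J(t,s,\lambda)\geq\min\{s-c,\ \tfrac79t,\ \lv+2\lambda\},
\]
and we apply~\eqref{eq:withw} and~\eqref{eq:two} again. Finally, $d_X(x_0,Y)\ll\|z\|$. So $(\lv,L')$ is admissible for some $L'\geq L$, and replacing $L$ by $L'$ only weakens the bound.
\end{proof}

\section{Multilinear Kakeya and growth of dimension}\label{sec:kakeya}

The next proposition carries lower bounds along the lines $t+s=\text{const}$.

\begin{propos}\label{prop:propagate}
Let $t_0$ and $\phi$ be continuous nondecreasing functions on $[0,b]$, with $0\leq t_0(b')\leq b'$ and $\phi$ $2$-Lipschitz. Suppose that
\[
I\bigl(t_0(b'),b'-t_0(b')\bigr)\geq\phi(b')\qquad\text{for all }b'\in[0,b].
\]
Then $I(t,s)\geq\min\{3s,\phi(t+s)\}$ whenever $t+s\leq b$ and $t\geq t_0(t+s)$.
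\end{propos}

We use the multilinear Kakeya inequality of Bennett, Carbery, and Tao~\cite{BCT} and Guth~\cite{Gu}, in the form due to Bourgain and Guth~\cite{BG}; see~\cite[Thm.~1]{CV}. If $\mathcal T$ is a finite family of $\delta$-neighborhoods of lines in $\R^3$, with unit directions $e(T)$, then
\begin{equation}\label{eq:kakeya}
\int\Bigl(\sum_{T_1,T_2,T_3\ni x}|e(T_1)\wedge e(T_2)\wedge e(T_3)|\Bigr)^{1/2}dx\ll\delta^3(\#\mathcal T)^{3/2}.
\end{equation}

Call a time $t'$ \emph{$S$-ambiguous} if there are $t_i\to t'$ and $\sigma_i\to0$ with $J(t_i,S,\sigma_i)>I(t_i,S)$. At such times~\eqref{eq:t1} improves by a factor of $3$.

\begin{lemma}\label{lem:triple}
Let $t+\tau$ be $S$-ambiguous, and let $0<\tau<s<S$. If both derivatives exist, then
\[
\partial_sI(t+\tau,s-\tau)\geq3\min\{\partial_sI(t,s),1\}.
\]
\end{lemma}

\begin{proof}
Suppose first that $t'=t+\tau$ itself satisfies $J(t',S,\sigma)>I(t',S)$, where $3\sigma<\min\{\tau,s-\tau\}$. For $\lambda<\tau$ put
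\[
Q=[v_{t'}]_{s-\tau},\qquad Q'=[v_{t'}]_{s-\tau+\lambda},\qquad\Xi=([v_t]_s,\gamma_{t,t'},Q).
\]
We will show that
\begin{equation}\label{eq:entkakeya}
\Ent(Q'|Q)\geq3\Ent(Q'|\Xi)-3\sigma.
\end{equation}
Arrange~\eqref{eq:uniform} for all tuples of these variables and $[\ell_{t'}]_\sigma$.

On an atom of $\Xi$, the line $\ell_{t'}$ varies by $\la2^{-n\tau}$. By~\eqref{eq:gamma}, the point $v_{t'}$ stays at distance $\la2^{-ns}$ from an affine line in this direction. Fix a value of $Q$ and a corresponding lift $f^*$ at time $t'$. Map $W$ to $W_0$ by applying $f^*$ and projecting. By Lemma~\ref{lem:local}, this map distorts distances between our points by factors $\approx1$. It takes our directions to within $\la2^{-n(s-\tau)}$ of the conic $H.\R E_{12}$. Thus each atom of $\Xi$ gives a tube in $W_0$, of radius $\approx2^{-n(s-\tau+\lambda)}$. The tube contains a ball of comparable radius around the image of each cube $Q'$ which the atom meets.

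Each value of $Q'$ meets $\mu\approx2^{n\Ent(\Xi|Q')}$ atoms of $\Xi$. Moreover
\[
\Ent([\ell_{t'}]_\sigma\mid Q')\geq J(t',S,\sigma)-I(t',S)>0.
\]
By~\eqref{eq:uniform}, only a negligible proportion of these $\mu$ tubes have direction in a given ball of radius $2^{-n\sigma}$. So most triples of them have pairwise $2^{-n\sigma}$-separated directions. By the Vandermonde determinant, such a triple has wedge product $\ga2^{-3n\sigma}$. Now~\eqref{eq:kakeya} gives
\[
\Ent(Q'|Q)+\tfrac32\Ent(\Xi|Q')-\tfrac32\sigma\leq\tfrac32\Ent(\Xi|Q).
\]
Since $\Ent(\Xi|Q)-\Ent(\Xi|Q')=\Ent(Q'|Q)-\Ent(Q'|\Xi)$, this is~\eqref{eq:entkakeya}.

In general, apply~\eqref{eq:entkakeya} at $(t_i,\sigma_i)$, and bound $\Ent(Q'|\Xi)$ by~\eqref{eq:p1}. Let $i\to\infty$, using the continuity of $I$, and then let $\lambda\to0$.
\end{proof}

Call $(t,s)$ \emph{rigid} if $I(t,y)=\min\{3y,I(t,s)\}$ for all $y\leq s$. The rigid pairs form a closed set.

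\begin{lemma}\label{lem:rigid}
If $t,s>0$ and $(t,s)$ is not rigid, then $J(t,s,\tau)=I(t,s)$ for all small $\tau$.
\end{lemma}

\begin{proof}
We first show that $(t_*,S)$ is rigid whenever there are $S$-ambiguous times strictly decreasing to $t_*$. Let
\[
B=\{y\in(0,S):\partial_sI(t_*,y)>0\},
\]
and let $t_*+\tau$ be ambiguous. Apply Lemma~\ref{lem:triple} successively through arbitrarily many ambiguous times between $t_*$ and $t_*+\tau$. The derivative triples at each step until it reaches $3$. So $\partial_sI(t_*+\tau,y-\tau)=3$ for almost every $y\in B$ with $y>\tau$. For $\tau<y_1<y_2<S$, this gives
\begin{equation}\label{eq:block}
\begin{aligned}
I(t_*+\tau,y_2-\tau)-I(t_*+\tau,y_1-\tau)&\geq3|B\cap[y_1,y_2]|\\
&\geq I(t_*,y_2)-I(t_*,y_1).
\end{aligned}
\end{equation}
Letting $\tau\to0$ shows that $\partial_sI(t_*,\cdot)\in\{0,3\}$ almost everywhere.

Suppose that this derivative is $0$ at $y_1$ and $3$ at some $y_2>y_1$. By Lemma~\ref{lem:basic}(3) and monotonicity in time,
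\begin{align*}
I(t_*+\tau,y_2-\tau)&\leq I(t_*,y_2)-\tau+o(\tau),\\
I(t_*+\tau,y_1-\tau)&\geq I(t_*,y_1)-o(\tau).
\end{align*}
This contradicts~\eqref{eq:block}. Hence the derivative is $3$ on an initial interval and $0$ afterwards, and $(t_*,S)$ is rigid.

Now suppose that $J(t,s,\tau)-I(t,s)=\beta>0$, where $\tau<\min\{t,s/2\}$. Put $S=s-\tau$ and $t_i=t-i\tau/q$. The cube $[v_t]_s$ and the element $\gamma_{t_i,t}$ determine $[v_{t_i}]_S$. So Lemma~\ref{lem:basic}(2) and the chain rule give
\[
\beta\leq\sum_{i=0}^{q-1}\Ent(\gamma_{t_{i+1},t_i}\mid[v_{t_i}]_S)=\sum_{i=0}^{q-1}\bigl(J(t_i,S,\tau/q)-I(t_i,S)\bigr).
\]
Each term is at most $\tau/q$. Therefore the intervals $[t_{i+1},t_i]$ with a positive term have total length at least $\beta$. The points covered for infinitely many $q$ form a set of positive measure, and they are $S$-ambiguous. One of them is a limit of others from the right. So $(t_*,s-\tau)$ is rigid for some $t_*\in[t-\tau,t]$. If this happens for arbitrarily small $\tau$, then $(t,s)$ is rigid.
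\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:propagate}]
Fix $\eta>0$ and put $F(t,s)=\min\{3s,\phi(t+s)\}-\eta$. Suppose that $I\leq F$ somewhere in the compact region of the statement. Choose such a point $(t,s)$ with $t$ minimal. Then $s>0$ and $t>t_0(t+s)$. For small $\tau$ and $|y-s|\leq\tau$, the point $(t-\tau,y)$ lies in the region. Hence
\begin{equation}\label{eq:contact}
I(t-\tau,y)+2(s+\tau-y)>F(t-\tau,y)+2(s+\tau-y)\geq F(t,s).
\end{equation}
It suffices to show that $I(t,s)$ is at least the left side for some such $y$.

If $(t,s)$ is not rigid, then $I(t,s)=J(t,s,\tau)$ by Lemma~\ref{lem:rigid}. The claim follows from Proposition~\ref{prop:plank}, since $\tau+(s-y)_+\geq s+\tau-y$.

If $(t,s)$ is rigid, then $I(t,\cdot)$ is constant on $[s-\tau,s]$, because $I(t,s)<3s$. By~\eqref{eq:t1}, $I(t-\tau,\cdot)$ is constant on $[s,s+\tau]$. Thus $I(t,s)\geq I(t-\tau,s)=I(t-\tau,s+\tau)$, and we take $y=s+\tau$.
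\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

\subsection{Proof of Proposition~\ref{prop:main}}
Let $b=t+s>0$. In case~(1) of Proposition~\ref{prop:closing}, apply Proposition~\ref{prop:propagate} with $t_0(b')=\phi(b')=b'/3$. In case~(2), take $c=9b/25$ and
\[
t_0(b')=\tfrac9{16}(b'-c)_+,\qquad\phi(b')=\min\{\tfrac79t_0(b'),\ \lv+2(b'-L)_+\}.
\]
For $b'\geq c$ we have $b'-t_0(b')-c=\frac79t_0(b')$, so the hypothesis of Proposition~\ref{prop:propagate} holds. Since $t_0(b)=c\leq t$ and $\frac79c=\frac7{25}b$, the result follows.\qed

\subsection{The upper bound}
Fix a periodic orbit $Y$ and put $\Delta=\Delta_Y$. Since $\vol(Y)\gg1$, we may assume that $\Delta\leq1/\rho$. Then $x_0=\exp(w)y$ with $y\in Y$, $w\in\mathfrak r$, and $\|w\|\ll\Delta/T^2$. Put $R=1+\Delta(1+\Delta)/\rho$.

The right Haar measure of $P$ is $dp_{11}\,dp_{12}$. So the elements of $B_P(T)$ with $|p_{11}|\leq R/T$ are covered by $O(R)$ unit balls of $P$. They contribute $O(R\rho^4)$ to $M$, which is acceptable.

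For the other $p\in B_P(T)$, the $(1,2)$ entry of $\Ad(p)w$ is $O(\Delta)$ and the remaining entries are $O(\Delta/R)$. Since $\exp(w)$ is a real linear combination of $\one$ and $w$, it follows that
\[
p\exp(w)p^{-1}=e\exp(zE_{12}),\qquad\|e-\one\|\ll\rho,\quad|z|\ll\Delta,
\]
where $E_{12}\in\mathfrak r$. So the $\rho$-neighborhood of these points $px_0$ lies in $\Omega.Y$, where $\Omega$ is a set of elements of the same form.

By unfolding, $m_X(\Omega.Y)$ is $\ll\vol(Y)$ times the invariant measure of $\Omega.\one$ in $\mathcal Q=G/H$. That measure is comparable to Euclidean volume on $\mathcal Q$ divided by the norm. Each point of $\Omega.\one$ is within $O(\rho(1+|z|))$ of $\one+zE_{12}$ for some $|z|\ll\Delta$. So its measure is
\[
\ll\rho^3+\int_0^{C\Delta}\rho^2(1+z)\,dz\ll\rho^2(\rho+\Delta)(1+\Delta).
\]
This proves the upper bound in Theorem~\ref{thm:main}(1).\qed

\subsection{The lower bounds}
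Assume $\eps<1$. By~\eqref{eq:nondiv}, an element of $P$ bounded in terms of $\inj(x_0)$ moves $x_0$ into $X_{\rm cpt}$. This changes $T$ and $\Theta$ by bounded factors. After halving $\eps$, it suffices to treat $x_0\in X_{\rm cpt}$ and $T\geq\rho^{-4.99}$.

\smallskip
\emph{Reduction to $T\leq\rho^{-C}$.} Call a periodic orbit small if its volume is at most $\rho^{-4}$. The other orbits contribute at least $\rho^{-1}$ to~\eqref{eq:Theta}. By~\eqref{eq:isolation} there is $C_0\geq10$ such that, near $X_{\rm cpt}$, distinct local leaves of small orbits are $\rho^{C_0}$-separated. Put $\varrho=\rho^{2C_0}$, and suppose that $T>\varrho^{-1}$. We will find $x_1\in X_{\rm cpt}$ and $T_1\in[\rho^{-5},\varrho^{-1}]$ with
\[
B_P(T_1).x_1\subset B_P(T).x_0,\qquad\Theta(x_1,T_1,\rho)\gg\min\{\Theta(x_0,T,\rho),\rho^{-1}\}.
\]

If no small orbit is within $\varrho$ of $x_0$, take $x_1=x_0$ and $T_1=\varrho^{-1}$. Otherwise let $Y$ be such an orbit, let $d=d_X(x_0,Y)$, and write $x_0=\exp(w)y$ with $y\in Y$, $w\in\mathfrak r$, and $\|w\|\asymp d$. Choose $k\geq0$ with $2^k\asymp\min\{\varrho/d,\varrho T^2\}$. By~\eqref{eq:nondiv} there is $r\in[0,1]$ with
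\[
x_1=a^ku_rx_0\in X_{\rm cpt}\quad\text{and}\quad\|\Ad(a^ku_r)w\|\asymp2^kd.
\]
(If $k$ is bounded, keep $x_1=x_0$.) Take $T_1\asymp\min\{2^{-k/2}T,\varrho^{-1}\}$, so that $T_1\gg\rho^{-C_0}$. By separation, $T_1^2d_X(x_1,Y')\gg\rho^{-C_0}$ for every other small orbit $Y'$. Also $T_1^2d_X(x_1,Y)$ is comparable to $T^2d$ or to $\varrho^{-1}$. This completes the reduction.

\smallskip
\emph{The limiting argument.} If the theorem fails, there is a sequence of data $(x_0,T,\rho)$ in the reduced range, with $\rho\to0$, along which one of the following holds:
\begin{enumerate}
\item[(a)] $M<\rho^\eps\min\{1,\Theta\}$;
\item[(b)] $\Theta\geq\rho^{-\eps}$ and $1-M\geq\rho^{o(1)}$.
\end{enumerate}
Put $n=\lceil\log_2(1/\rho)\rceil$. Along a subsequence,
\[
\tfrac2n\log_2T\to t\in[9.98,\infty)\quad\text{and}\quad\tfrac1n\log_2\Theta\to\mu\in[-3,\infty].
\]
By~\eqref{eq:Theta}, every admissible pair satisfies
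\begin{equation}\label{eq:admissible}
\lv+(t+1-L)_++(t-L)_+\geq3+\mu.
\end{equation}

Let $0<\eta\leq0.02$, $0\leq s'\leq1+\eta$, and $t'-s'\geq t-1-\eta$. We claim that, for every regular event,
\begin{equation}\label{eq:final}
J(t',s',s')\geq4s'+\min\{0,\mu-5\eta\}.
\end{equation}
By Proposition~\ref{prop:plank}, there is $y\in[0,2s']$ with
\[
J(t',s',s')\geq s'+I(t'-s',y)+(2s'-y)+(s'-y)_+.
\]
We insert the three terms of Proposition~\ref{prop:main} in turn. The term $3y$ gives at least $4s'$. With the second term the right side is smallest at $y=2s'$. There it is at least $4s'$, because $t'-s'\geq8.9$ and $s'\leq1.02$.

For the third term, put $u=t'-s'-L$. The subadditivity of $(\cdot)_+$ gives
\[
2(u+y)_++(2s'-y)+(s'-y)_+\geq(u+2s')_++(u+s')_+.
\]
So in this case
\[
J(t',s',s')-4s'\geq\lv+(u+2s')_++(u+s')_+-3s'.
\]
The right side is nondecreasing and $2$-Lipschitz in $u$. For fixed $u$ it is nonincreasing and $3$-Lipschitz in $s'$. At $u=t-1-L$ and $s'=1$ it is at least $\mu$, by~\eqref{eq:admissible}. This proves~\eqref{eq:final}.

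Apply~\eqref{eq:volume} at $(t-\eta,1)$. It gives $M\ga2^{n(\min\{0,\mu\}-11\eta)}$, which contradicts~(a) for small $\eta$. In case~(b) we have $\mu\geq\eps$. If $5\eta\leq\eps$, then all the pairs $(t',s')$ above are full. Proposition~\ref{prop:density}, applied at $(t-\eta/2,1)$ with $\eta/2$ in place of $\eta$, shows that $1-M$ is negligible. This contradicts~(b), and Theorem~\ref{thm:main} is proved.\qed

\subsection{Proofs of the corollaries}
Suppose that Corollary~\ref{cor:LM}(2) fails. Put $\rho=T^{-\delta(1/3-\eps)}$, so that $T^A\geq\rho^{-5}$. An orbit of volume greater than $T^\delta$ contributes at least $T^\delta\rho^3=T^{3\delta\eps}$ to $\Theta(x_0,T^A,\rho)$. Any other orbit has $\Delta_Y\geq T^{\delta/3}$, and contributes $\gg T^{2\delta\eps}$. Theorem~\ref{thm:main}(2) therefore gives $M\geq1-\rho^\kappa$. A ball of radius $\rho^{\kappa/7}$ centered in $X_{\rho^{\kappa/7}}$ has measure greater than $\rho^\kappa$, so it meets the $\rho$-neighborhood of the orbit. After decreasing $\kappa$, we obtain both assertions in Corollary~\ref{cor:LM}(1).

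To see that the exponents are optimal, let $Y$ be a periodic orbit and let $\delta$ be small. Take $x_0$ in a fixed compact set and at distance $2/T$ from $Y$. By~\eqref{eq:isolation}, alternative~(2) fails for large $T$. The upper bound gives
\[
M(x_0,T^{A'},\rho)\ll\rho^2(1+T^{2A'-1})^2,
\]
which tends to $0$ if $\frac12\leq A'<\frac12+\frac\delta6$ and $\eps$ is small. Next, translating $Y$ by the commensurator of $\Gamma$ produces periodic orbits $Y'$ of arbitrarily large volume. Take $x_0\in Y'\cap X_{\rm cpt}$ and $T^\delta=\vol(Y')/2$. Again~(2) fails, while $M\ll T^\delta\rho^3$ for every radius. So $\frac13$ cannot be increased.

Finally, for Corollary~\ref{cor:periodic}, assume $\eps<1/3$, and take $x_0\in Y\cap X_{\rm cpt}$ and $\rho=\vol(Y)^{-1/3+\eps}$. By~\eqref{eq:isolation}, the other orbits of volume at most $\vol(Y)$ stay a positive distance from $x_0$. Hence $\Theta(x_0,T,\rho)=\vol(Y)\rho^3=\vol(Y)^{3\eps}$ for large $T$. Since $B_P(T).x_0\subset Y$, the corollary follows from Theorem~\ref{thm:main}(2).\qed

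\end{document}
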